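\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\pr}{\operatorname{pr}}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\HH{\mathbb H}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\del{\delta}
\def\Del{\Delta}
\def\eps{\epsilon}
\def\si{\sigma}
\def\cS{\mathcal S}
\def\cH{\mathcal H}

\begin{document}

\title{Finite presentability and critical exponent of Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely presented Kleinian group $\Ga\subset\Isom(\HH^n)$ of critical exponent less than $3$ has finitely many cusps of rank $\ge2$ and is hyperbolic relative to them. The dimension $n$ is arbitrary and $\Ga$ need not be geometrically finite. In particular, $\Ga$ is virtually of finite type, and it is word-hyperbolic unless it contains $\Z^2$. The statement fails for critical exponent $4$.
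\end{abstract}

\section{Introduction}

A finitely generated Kleinian group in $\Isom(\HH^3)$ may have complicated geometry, but its algebra is under control. By theorems of Scott, Sullivan and Thurston, it is virtually of finite type, it has finitely many cusps, and it is hyperbolic relative to them. In higher dimensions these conclusions fail even for finitely presented groups: in $\HH^7$ such a group can have infinitely many cusps of maximal rank and an infinite Betti number \cite{IMM8}. Kapovich \cite{Ksurvey,K} proposed that the finiteness theorems should survive in every dimension when the critical exponent $\del(\Ga)$ is small. We prove a theorem of this kind in the range $\del(\Ga)<3$, which contains geometrically infinite groups.

For a Kleinian group $\Ga$, that is, a discrete subgroup of $\Isom(\HH^n)$, let $\Pi$ be a set of representatives of the conjugacy classes of maximal parabolic subgroups of virtual rank $\ge2$.

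\begin{thm}\label{main}
Let $\Ga\subset\Isom(\HH^n)$ be a finitely presented Kleinian group with $\del(\Ga)<3$. Then $\Pi$ is finite and $\Ga$ is hyperbolic relative to $\Pi$.
\end{thm}

\begin{cor}\label{cor1}
Under the same assumptions:

1. $\Ga$ is word-hyperbolic if and only if it does not contain $\Z^2$.

2. Every torsion-free subgroup of finite index in $\Ga$ has a finite Eilenberg--MacLane space.

3. $\Ga$ has finitely many conjugacy classes of elements of finite order.

4. The virtual relative cohomological dimension satisfies $vcd(\Ga,\Pi)\le\del(\Ga)+1$.
\end{cor}

\begin{cor}\label{cor2}
Let $G\subset\Isom(\HH^n)$ be a convex-cocompact group whose limit set has Hausdorff dimension less than $3$. Then every finitely presented subgroup of $G$ is word-hyperbolic.
\end{cor}

Kapovich \cite{K} bounded the virtual homological dimension of $(\Ga,\Pi)$ by $\del(\Ga)+1$, and deduced that a finitely presented group with $\del(\Ga)<1$ is virtually free; see \cite{CMW} for extensions of his inequality. Liu and Wang \cite{LW1,LW2} proved that a finitely generated group with $\del(\Ga)<1$ is geometrically finite; see also Hou \cite{Hou}. To our knowledge, $\del(\Ga)<1$ is the largest range in which the literature gives the conclusion of Theorem \ref{main} for all $n$. Geometric finiteness cannot account for the theorem, since the fiber group of a fibered closed hyperbolic $3$-manifold is geometrically infinite and has exponent $2$. For exponents below $3$, the theorem answers the question raised in \cite[Section 2.2]{K}, whether $\Pi$ is finite for groups of finite type. Corollary \ref{cor2} is an analogue of Gersten's theorem \cite{Gersten} on subgroups of hyperbolic groups of cohomological dimension $2$. The group $G$ in the corollary can have cohomological dimension $3$, where Gersten's theorem fails in general \cite{Brady}.

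Finite presentability cannot be replaced by finite generation, in view of the examples of Kapovich and Potyagailo \cite{KP}. We do not know whether the constant $3$ is optimal. It cannot be replaced by any number larger than $4$, because the conclusion fails for the fiber groups of the hyperbolic $5$-manifolds of Italiano, Martelli and Migliorini \cite{IMM5}; see Proposition \ref{example}.

\begin{prob}
Does Theorem \ref{main} hold for $\del(\Ga)<4$?
\end{prob}

{\em Sketch of the proof of Theorem \ref{main}.} Suppose for simplicity that $\HH^n/\Ga$ has no thin part. Every loop in the Cayley graph bounds a singular disk lying within bounded distance of an orbit $\Ga o$. The main step is to show that such a disk can look two-dimensional from a point $x\in\HH^n$ only if $x$ is close to $\Ga o$.

If the disk looks two-dimensional from $x$, then a definite measure of hyperplanes $H$ cut it in a connected set of definite visual size. Consider the coordinate functions of the visual sphere at $x$. Their gradients decay like $e^{-d(x,\cdot)}$, and the measure of those $H$ which pass near a given point decays at the same rate. The mean energy of these functions along $H$ is therefore governed by the Poincar\'e series at the exponent $3$. In this way $x$ contributes a definite amount to the von Neumann dimension of a space of finite energy functions along hyperplanes. On the other hand, this dimension is finite, since the hyperplanes passing near $o$ have finite measure. Hence $x$ stays in a compact part of $\HH^n/\Ga$.

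It follows that the essential part of the disk can be moved into a bounded neighborhood of the geodesic cone over its boundary while staying close to $\Ga o$. This gives a weak form of the linear isoperimetric inequality, which suffices for hyperbolicity.

\medskip
Several ingredients are borrowed. The invariant measure on hyperplanes is used as a space of walls in \cite{Robertson}. Constructing $\ell^p$-cocycles from Lipschitz functions at infinity is standard; see \cite{BP}. The dimension count is the usual one for measured equivalence relations; see \cite{Gaboriau}. The binary trees of Section \ref{sec:spots} are modeled on those of Bishop and Jones \cite{BJ}, and measuring area by Lipschitz maps to the plane goes back to Gromov \cite{Gromov}.

\section{Preliminaries}

\subsection{Geometric preliminaries}

We write $d$ for the hyperbolic metric, $N_r(Y)$ for the closed $r$-neighborhood of a set $Y\subset\HH^n$, and $o$ for a base point. The critical exponent $\del(\Ga)$ is the infimum of those $s>0$ for which $\sum_{\ga\in\Ga}e^{-sd(o,\ga o)}$ converges. The Gromov product $(p|q)_y=\frac12(d(y,p)+d(y,q)-d(p,q))$ satisfies
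\begin{equation}\label{gp}
\begin{gathered}
(p|q)_y\le d(y,[p,q])\le (p|q)_y+1,\\
(p|q)_y\ge\min\{(p|z)_y,(z|q)_y\}-1 .
\end{gathered}
\end{equation}

\medskip
{\bf The upper half-space.} In an upper half-space model, $|p-q|$, $\diam$ and $\dist$ refer to the Euclidean metric. We let $h(p)$ be the height of $p$, $\bar p$ its projection to the boundary, and $B(p,r)$ the intersection of the closed Euclidean $r$-ball about $p$ with $\HH^n$. For $t>0$, let $p[t]$ be the point obtained by raising $p$ vertically by the Euclidean distance $t$. We will use the following estimates without further comment:
$$
\Big|\log\frac{h(p)}{h(q)}\Big|\le d(p,q)\le\frac{|p-q|}{\min\{h(p),h(q)\}},\qquad |p-q|\le e^{d(p,q)}h(p),
$$
and $d(p[t],p[t'])\le|\log(t/t')|$. The formula $\cosh d(p,q)=1+\frac{|p-q|^2}{2h(p)h(q)}$ shows that for every $K$ there is $K'$ such that
\begin{equation}\label{height}
h(a)\le2t,\quad v\in B(a,Kt)\quad\Longrightarrow\quad h(v)\le K't\,e^{-d(a[t],v)}.
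\end{equation}

\begin{lem}\label{top}
There is an absolute constant $C_1$ with the following property. If $h(a)\le2t$, $q,q'\in B(a,20t)$ and $|q-q'|\ge t/20$, then $d(a[t],[q,q'])\le C_1$.
\end{lem}
\proof The segment $[q,q']$ lies in the convex set $B(\bar a,22t)$, and its highest point has height at least $|q-q'|/2\ge t/40$. \qed

\medskip
{\bf Hyperplanes.} The space of hyperplanes in $\HH^n$ carries an isometry-invariant measure $dH$, for which the hyperplanes meeting a compact set have finite measure. On hemispheres with center $\xi\in\R^{n-1}$ and radius $r$ it is given by $r^{-n}d\xi\,dr$. For such a hemisphere $H$,
\begin{equation}\label{disthyp}
\sinh d(y,H)=\frac{\big|\,|y-\xi|^2-r^2\big|}{2r\,h(y)} .
\end{equation}

\medskip
{\bf Thin parts.} Let $\Ga$ be torsion-free. Each nontrivial element lies in a unique maximal elementary subgroup $P$. This subgroup is its own normalizer, and is either cyclic loxodromic or parabolic. In the first case let $Q_P$ be its axis. In the second case place its fixed point at $\infty$. By Bieberbach's theorem, $P$ is finitely generated and virtually abelian, and acts properly and cocompactly on an affine subspace $W\subset\R^{n-1}$; we set $Q_P=W\times[1,\infty)$. In both cases $Q_P$ is convex and $P$-invariant. Define
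$$
T_P(\eps)=\{z\in\HH^n: d(z,\ga z)\le\eps\ \hbox{ for some }\ga\in P\setminus\{1\}\}.
$$

\begin{lem}\label{thin}
1. A geodesic segment with endpoints in $T_P(\eps)$ lies in $N_1(T_P(\eps))$.

2. For every $D$ there is $\eps>0$ such that the sets $T_P(\eps)$ are at distance greater than $D$ from each other and from $\Ga o$.
\end{lem}
\proof 1. If $T_P(\eps)$ is nonempty, it is star-like with respect to a point of the axis or to the parabolic fixed point. Geodesic triangles in $\HH^n$ are $1$-slim.

2. Let $\mu>0$ be smaller than the Margulis constant and than all $d(o,\ga o)$, $\ga\ne1$. Every isometry fixing a point $z$ has a positive power which moves all points of $N_{D+1}(z)$ by less than $\mu$. This is an open condition and the stabilizer of $z$ is compact. Hence it also holds for all isometries moving $z$ by at most some $\eps>0$. Thus, if $z\in T_P(\eps)$, a nontrivial element of $P$ moves all of $N_{D+1}(z)$ by less than $\mu$. This ball therefore misses $\Ga o$. If $\eps\le\mu$, then by the Margulis lemma it also misses $T_{P'}(\eps)$ for $P'\ne P$. \qed

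\subsection{Algebraic preliminaries}\label{alg}

Let $P_1,\dots,P_k$ be subgroups of a group $\Ga$, with finite generating sets $S_i$ contained in a finite generating set of $\Ga$. The {\em cusped graph} $Z$ is obtained from the Cayley graph by attaching a combinatorial horoball to each coset $\ga P_i$. This horoball has vertices $(g,m)$, where $g\in\ga P_i$, the {\em level} $m$ is a nonnegative integer, and $(g,0)=g$. The vertex $(g,m)$ is joined to $(g,m+1)$, and to every $(g',m)$ with $0<d_{S_i}(g,g')\le2^m$. By \cite[Theorem 3.25]{GM}, $\Ga$ is hyperbolic relative to $P_1,\dots,P_k$ if and only if $Z$ is Gromov-hyperbolic. We will verify the latter by means of

\begin{thm}[Bonk \cite{Bonk}]\label{bonk}
Suppose that a geodesic metric space is not Gromov-hyperbolic. Then there is $K$ such that, for arbitrarily large $r$, one can find a geodesic segment, a point $m$ on it, and a path of length at most $Kr$ which joins the endpoints of the segment and misses the open $r$-ball about $m$.
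\end{thm}

\begin{lem}\label{reduction}
Suppose that a Kleinian group $\Ga$ has a subgroup of finite index which is finitely generated and hyperbolic relative to finitely many virtually abelian subgroups. Then $\Pi$ is finite and $\Ga$ is hyperbolic relative to $\Pi$.
\end{lem}
\proof We may assume that $\Ga$ is nonelementary. By Dru\c{t}u's theorem \cite{Drutu}, $\Ga$ is hyperbolic relative to finitely many subgroups, each of which embeds quasi-isometrically in one of the given ones. These subgroups have polynomial growth, hence are elementary. The finite and virtually cyclic ones can be discarded \cite[Theorem 2.40]{Osin}, and the others are parabolic of rank $\ge2$. In a relatively hyperbolic group the peripheral family is almost malnormal, and every virtually abelian subgroup of rank $\ge2$ is conjugate into a peripheral subgroup. Therefore the remaining subgroups represent exactly the classes in $\Pi$. \qed

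\section{Two-dimensional spots of singular disks}\label{sec:spots}

\subsection{Anchors}

Let $\Del\subset\R^2$ be the closed unit disk. A {\em continuum} is a nonempty compact connected set. For a continuum $S\subset\R^2$, let $\hat S$ be the union of $S$ with the bounded components of $\R^2\setminus S$. We say that $S$ {\em surrounds} a continuum $A$ if $A$ lies in the open set $\hat S\setminus S$. We recall some standard facts of plane topology.

\smallskip
(a) If $S$ surrounds $A$, then it surrounds $\hat A$. A continuum which meets $\hat S$ either meets $S$ or is surrounded by $S$.

(b) If $S,S'$ are disjoint and $\hat S\cap\hat S'\ne\emptyset$, then one of them surrounds the other.

(c) If $S_i\to S$ in the Hausdorff topology, then every neighborhood of $\hat S$ contains $\hat S_i$ for large $i$.

(d) If a compact set separates two points of the plane, then so does one of its components. Every neighborhood of a continuum contains a Jordan curve surrounding it.

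\smallskip
Let $\cS$ be a family of continua in $\Del$ which is closed in the Hausdorff topology. An {\em anchor} of $\cS$ is a member of $\cS$ which is not surrounded by any member of $\cS$.

\begin{lem}\label{anchor}
1. The anchors of $\cS$ form a compact family.

2. If $\{q\}\in\cS$, then $q\in\hat A$ for some anchor $A$.

3. If $A,A'$ are anchors and $\hat A\cap\hat A'\ne\emptyset$, then $A\cap A'\ne\emptyset$.
\end{lem}
\proof Being surrounded by a given continuum is an open condition, which gives Part 1. Part 3 follows from (b). By (c), the family $\{S\in\cS:q\in\hat S\}$ is compact and the area of $\hat S$ is upper semicontinuous on it. Let $A$ maximize this area. If $S\in\cS$ surrounded $A$, then $\hat A$ would be a compact subset of the open set $\hat S\setminus S$, contradicting maximality. \qed

\subsection{Spots and their slices}

From here to the end of Section \ref{sec:location} we fix a torsion-free Kleinian group $\Ga$ with $\del(\Ga)<3$, and a number $R_0>0$.

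\begin{defn}
A {\em window} consists of a continuous map $\phi:\Del\to\HH^n$, an upper half-space model of $\HH^n$, and a ball $O=B(a_*,r_*)$ in this model, such that
$$
\phi(\partial\Del)\cap O=\emptyset,\qquad \phi(\Del)\cap O\subset N_{R_0}(\Ga o).
$$
For $t>0$, let $\cS_t$ be the family of continua $S\subset\Del$ with $\phi(S)\subset O$ and $\diam\phi(S)\le t$. Its anchors are called {\em $t$-anchors}. A {\em spot} of the window is a triple $\si=(A,t,a)$, where $A$ is a $t$-anchor, $a\in\phi(A)$, and $B(a,100t)\subset O$. The {\em center} of $\si$ is $a[t]$. The spot is {\em terminal} if $h(a)>2t$.
\end{defn}

Thus a spot is a place which cannot be cut off from $\partial\Del$ by a curve with small image. The center of a terminal spot lies within $R_0+1$ of $\Ga o$.

For a nonterminal spot $\si=(A,t,a)$, let $\cH(\si)$ be the set of hemispheres with center within $t$ of $\bar a$ and radius in $[5t,6t]$. Its measure is a positive constant depending only on $n$.

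\begin{lem}\label{slice}
Let $\si=(A,t,a)$ be nonterminal and $H\in\cH(\si)$. There is a continuum $c$ surrounding $A$ with $\phi(c)\subset H$. For $0<u\le t$, let $c_u$ be the union of the $u$-anchors which meet $c$. Then:

1. $\phi(c_u)$ is a continuum of diameter at least $t$, contained in $B(a,10t)$.

2. If $u'\le u$, every $u$-anchor which meets $c$ also meets $c_{u'}$.
\end{lem}
\proof The set $\phi(A)\subset B(\bar a,3t)$ lies strictly inside the hemisphere $H$. The closed half-ball bounded by $H$ lies in $B(a,9t)\subset O$, so $\phi(\partial\Del)$ lies outside it. Thus $\phi^{-1}(H)$ separates $A$ from $\partial\Del$, and (d) provides $c$.

Every $q\in c$ lies in $\hat S$ for some $u$-anchor $S$. This $S$ belongs to $\cS_t$, so it does not surround $A$. By (a) it does not surround $c$, and therefore meets $c$. Hence the sets $\hat S$, for the $u$-anchors $S$ meeting $c$, cover $c$.

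By Lemma \ref{anchor}, $c_u$ is compact. Suppose that it is the disjoint union of two nonempty compact sets. Then the anchors meeting $c$ fall into two compact families. The corresponding unions of the sets $\hat S$ are compact by (c) and disjoint by Lemma \ref{anchor}. They cover $c$ and both meet $c$, which is impossible. So $c_u$ is a continuum. Clearly $\phi(c_u)\subset B(a,10t)$; in particular $c_u$ misses $\partial\Del$.

The set $\widehat{c_u}$ contains $c$, and hence $A$. By (a) and (d), there are Jordan curves arbitrarily close to $c_u$ which surround $A$. If $\diam\phi(c_u)<t$, such a curve would belong to $\cS_t$, contradicting the choice of $A$. This proves Part 1.

Finally, let $S$ be a $u$-anchor and $q\in S\cap c$. Then $q\in\hat S'$ for a $u'$-anchor $S'$ meeting $c$. Since $S'\in\cS_u$, it does not surround $S$, so it meets $S$. \qed

\subsection{Trees of spots}

Fix the constants
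$$
C_0=C_1+1,\qquad \theta=10^{-4}e^{-C_0},\qquad C_2=11+\log(1/\theta).
$$
Apply Lemma \ref{thin} with $D=2C_0+C_2+R_0+1$, and write $T_P=T_P(\eps)$. A point is {\em thick} if its distance from every $T_P$ exceeds $C_0$. A spot is {\em thick} if its center is. Points of $\Ga o$ and terminal spots are thick.

\begin{lem}\label{tree}
Let $\si$, $H$ and $c$ be as in Lemma \ref{slice}. There is a finite rooted binary tree of spots of the same window, with root $\si$, whose leaves are exactly its terminal vertices. The two children $(S_i,\theta u,b_i)$, $i=1,2$, of a vertex $(S,u,b)$ satisfy
$$
S_i\cap c\ne\emptyset,\qquad |b_i-b|\le11u,\qquad |b_1-b_2|\ge u/10 .
$$
If $\si$ is thick, all vertices can be chosen thick.
\end{lem}
\proof Suppose that a nonterminal vertex $(S,u,b)$ has been constructed. The continuum $\phi(c_{\theta u})$ has diameter at least $u$ and contains a point $b_0\in B(b,10u)$. For the root this follows from Part 1 of Lemma \ref{slice}, and for the other vertices from Part 2. Hence it contains subcontinua $K_1,K_2$ which lie in the shells
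$$
u/10\le|\cdot-b_0|\le2u/10,\qquad 3u/10\le|\cdot-b_0|\le4u/10
$$
respectively, and join their boundary spheres. Choose $b_i\in K_i$, and a $\theta u$-anchor $S_i$ meeting $c$ with $b_i\in\phi(S_i)$. The resulting triples are spots. The construction ends because $h$ has a positive minimum on $\phi(\Del)$.

Suppose that $b[u]$ is thick, but no point $b'[\theta u]$ with $b'\in K_i$ is thick. Then $h\le2\theta u$ on $K_i$. By connectedness, all the points $b'[\theta u]$ lie within $C_0$ of a single $T_P$. So each $b'\in K_i$ is within Euclidean distance $\theta u+3e^{C_0}\theta u<u/100$ of $T_P$. Since $\diam K_i\ge u/10$, there are points $q,q'\in T_P\cap B(b,20u)$ with $|q-q'|\ge u/20$. Lemmata \ref{top} and \ref{thin} give $d(b[u],T_P)\le C_0$, a contradiction. Thus the children of a thick vertex can be chosen thick. \qed

\medskip
We record three properties of these trees.

\smallskip
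(T1) The centers of a vertex and of its child are within distance $C_2$.

(T2) If $(S',u',b')$ is the child $(S_i,\theta u,b_i)$ or one of its descendants, then $\phi(S')$ and $b'[u']$ lie in $B(b_i,13\theta u)$.

(T3) For each leaf $(S,u,b)$ there is a point $q\in\phi(S\cap c)$. It lies in $H\cap N_{R_0}(\Ga o)$, and $d(q,b[u])\le2$.

\smallskip
We call the subtrees growing from the two children of the root the {\em branches} of the tree.

\section{A dimension count along hyperplanes}

\subsection{Weights}

Nontrivial elements of $\Ga$ move thick points by more than $\eps$. Hence there is a $\Ga$-invariant uniformly separated set $X\supset\Ga o$ such that every thick point lies in $N_1(X)$. Fix $s$ with $\del(\Ga)<s<3$, and set
$$
L=C_1+2R_0+10,\qquad R=C_2+2R_0+10 .
$$
In this section and the next, $C$ denotes various positive constants which are independent of the window and the spots under consideration.

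The critical exponent gives no bound on the growth of $X$. We compensate for this by weighting each $v\in X$ with the part of the Poincar\'e series which remains after the heaviest direction is removed:
$$
w(v)=\inf_{z\in\HH^n}\ \sum_{p\in\Ga o,\ (p|z)_v\le L}e^{-sd(v,p)} .
$$
The function $w$ is $\Ga$-invariant, and $w(o)\ge1$.

\begin{lem}\label{weights}
1. $w(v)\to0$ as $d(v,\Ga o)\to\infty$.

2. If $v$ lies within $1$ of the center of a spot, then $w(v)>0$.
\end{lem}
\proof 1. Taking $z=q\in\Ga o$ in the definition of $w$, we get
$$
w(v)^2\le\sum_{q\in\Ga o}e^{-sd(v,q)}\sum_{p\in\Ga o,\ (p|q)_v\le L}e^{-sd(v,p)}
\le\sum_{p,q\in\Ga o,\ (p|q)_v\le L}e^{-sd(p,q)} .
$$
By (\ref{gp}), a given pair $(p,q)$ occurs for at most $C(1+d(p,q))$ points $v\in X$. Therefore
$$
\sum_{v\in\Ga\backslash X}w(v)^2\le C\sum_{\ga\in\Ga}(1+d(o,\ga o))\,e^{-sd(o,\ga o)}<\infty .
$$

2. If the spot is terminal, some $p\in\Ga o$ has $d(v,p)\le L$, and its term occurs for every $z$. Otherwise take a tree rooted at the spot, and a leaf in each branch. By (T2), (T3) and Lemma \ref{top}, there are $p_1,p_2\in\Ga o$ with $(p_1|p_2)_v\le C_1+2R_0+1$. By (\ref{gp}), for every $z$ the term of $p_1$ or that of $p_2$ occurs. \qed

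\subsection{Functions of finite energy}

Let $I$ be the set of ordered pairs $e=(v',v)$ of points of $X$ with $w(v'),w(v)>0$ and $d(v',v)\le R$. We regard them as the edges of a graph. For a hyperplane $H$ set
$$
I_H=\{(v',v)\in I: d(v,H)\le R\},\qquad J=I\cap(\Ga o\times\Ga o),\qquad J_H=J\cap I_H .
$$
For a function $g$ on $X$ put
$$
\nabla g(v',v)=\sqrt{w(v)}\,\big(g(v)-g(v')\big).
$$
Let $E_H\subset\ell^2(I_H)$ consist of the square-summable vectors of the form $\nabla g|_{I_H}$. It is the orthogonal complement of the vectors $(v',v)\mapsto\zeta(v',v)/\sqrt{w(v)}$, where $\zeta$ runs over the finite integral cycles of the graph $I_H$. Thus $E_H$ is closed, and the orthogonal projection $\pr_{E_H}$ depends measurably on $H$. Let $V_H\subset E_H$ be the closure of $\pr_{E_H}(\ell^2(J_H))$. Note that
\begin{equation}\label{perp}
\nabla g|_{I_H}\in E_H\cap V_H^\perp\quad\Longrightarrow\quad g(v')=g(v)\ \hbox{ for all }(v',v)\in J_H .
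\end{equation}
For $e\in I$, let $1_e$ be the corresponding basis vector, and define
$$
\kappa(e)=\int_{\{H:\ e\in I_H\}}\|\pr_{V_H}1_e\|^2\,dH .
$$

\begin{lem}\label{dimension}
$\sum_{e\in\Ga\backslash I}\kappa(e)<\infty$. In particular, $\kappa(v',v)\to0$ as $d(v,\Ga o)\to\infty$.
\end{lem}
\proof Let $U_H:\ell^2(J_H)\to\ell^2(I_H)$ be the partial isometry in the polar decomposition of $\pr_{E_H}|_{\ell^2(J_H)}$. It has range $V_H$, and depends measurably and equivariantly on $H$. For $e'\in J$ and $e\in I$ set
$$
m(e',e)=\int_{\{H:\ e',e\in I_H\}}|\langle U_H1_{e'},1_e\rangle|^2\,dH .
$$
Then $\kappa(e)=\sum_{e'\in J}m(e',e)$. The function $m$ is invariant under the diagonal action of $\Ga$, and $\Ga$ acts freely on $I$. Hence
$$
\sum_{e\in\Ga\backslash I}\kappa(e)=\sum_{e'\in\Ga\backslash J}\ \sum_{e\in I}m(e',e)\le\#(\Ga\backslash J)\int_{\{H:\ d(o,H)\le R\}}dH<\infty. \qed
$$

\section{Location of spots}\label{sec:location}

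The goal of this section is the following theorem, in which $\Ga$ is not assumed to be finitely generated.

\begin{thm}\label{location}
There are finitely many pairwise nonconjugate maximal parabolic subgroups $P_1,\dots,P_k\subset\Ga$ such that the centers of all spots of all windows lie within bounded distance of
$$
Y=\Ga o\ \cup\ \bigcup_{i=1}^k\Ga Q_{P_i}.
$$
\end{thm}

We begin with the thick spots.

\begin{prop}\label{thickspots}
There is $R_1$ such that the center of every thick spot lies in $N_{R_1}(\Ga o)$.
\end{prop}
\proof Suppose not. Given a window with a thick spot, consider the pairs $(\si_0,y)$ in which $\si_0$ is a thick spot of this window and $y\in X$ lies within $1$ of its center. The centers of the spots of one window form a bounded set, so only finitely many $y$ occur. Choose a pair for which $\tau=w(y)$ is minimal, and write $\si_0=(A_0,t_0,a_0)$.

By Lemma \ref{weights}, $\tau>0$, and there is a sequence of windows along which $\tau\to0$. Along this sequence $d(y,\Ga o)\to\infty$, because every bounded neighborhood of $\Ga o$ contains only finitely many orbits of $X$. We assume from now on that $\tau$ is sufficiently small; in particular $\tau\le1$.

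\smallskip
{\bf Step 1. A spot below which the weights grow slowly.} Fix an integer $N$ with $50e^R\theta^N\le e^{-2L-3}$, and put $t=\theta^Nt_0$. Take a tree of thick spots rooted at $\si_0$. By (T1), its vertices of generation at most $N$ are nonterminal. Choose a vertex $(A_i,t,a_i)$ of generation $N$ in each branch, and let
$$
\Omega_i=N_R\big(B(a_i,20t)\big)\subset B(a_i,50e^Rt),\qquad i=1,2 .
$$
Points of $\Omega_i$ have height at most $e^{-2L-3}t_0$, so their distance from $y$ is at least $2L+2$. If $v_i\in\Omega_i$, then (T2) and Lemma \ref{top} give $(v_1|v_2)_y\le C_1+1$.

Choose $z\in\HH^n$ such that
\begin{equation}\label{z}
\sum_{p\in\Ga o,\ (p|z)_y\le L}e^{-sd(y,p)}\le2\tau .
\end{equation}
By (\ref{gp}), there is an index $i$ such that $(v|z)_y\le L-1$ for all $v\in\Omega_i$. We keep this index and drop it from the notation. We thus have a thick nonterminal spot $\si=(A,t,a)$ and a set $\Omega$. The center $x=a[t]$ satisfies $d(x,y)\le NC_2+1$. We claim that
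\begin{equation}\label{growth}
\sum_{v\in X\cap\Omega,\ j\le d(x,v)<j+1}w(v)\le C\tau e^{sj},\qquad j=0,1,2,\dots
\end{equation}
Indeed, the definition of $w$ and the triangle inequality give
$$
w(v)\le e^{sd(y,v)}\sum_{p\in\Ga o,\ (p|y)_v\le L}e^{-sd(y,p)} .
$$
If $v\in\Omega$, each $p$ in this sum has $(p|v)_y=d(y,v)-(p|y)_v\ge L+2$. Since $(v|z)_y\le L-1$, inequality (\ref{gp}) forces $(p|z)_y\le L$. Moreover $v\in N_{L+1}([y,p])$, so a given $p$ occurs for at most $C$ of the points $v$ in (\ref{growth}). The claim now follows from (\ref{z}).

\smallskip
{\bf Step 2. A test function.} Let $G:\R^n\to\R^n$ be a $(C/t)$-Lipschitz map such that $G(p)=(p-a)/t$ for $|p-a|\le15t$, and $G(p)=0$ for $|p-a|\ge20t$. We apply $\nabla$ and the orthogonal projections to vector-valued functions coordinatewise.

Let $(v',v)\in I$. If $v\notin\Omega$, then $G(v')=G(v)=0$. If $v\in\Omega$, then by (\ref{height})
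$$
|G(v)-G(v')|\le Ch(v)/t\le Ce^{-d(x,v)} .
$$
A hemisphere with $d(v,H)\le R$ passes within Euclidean distance $e^Rh(v)$ of $v$. Once its center is fixed, its radius is confined to an interval of length $2e^Rh(v)$. So for $v\in\Omega$ the hemispheres $H\in\cH(\si)$ with this property have measure at most $Ch(v)/t\le Ce^{-d(x,v)}$. Combining these estimates with (\ref{growth}), we obtain for every $j\ge0$
\begin{equation}\label{tail}
\int_{\cH(\si)}\ \sum_{(v',v)\in I_H,\ d(x,v)\ge j}|\nabla G(v',v)|^2\,dH\le C\tau e^{-(3-s)j}.
\end{equation}
This is where the assumption $\del(\Ga)<3$ is used. In particular, for almost every $H\in\cH(\si)$ the coordinates of $\nabla G|_{I_H}$ belong to $E_H$.

\smallskip
{\bf Step 3. A lower bound.} For each such $H$ we show that
\begin{equation}\label{lower}
\|\pr_{V_H}\nabla G\|\ge\sqrt\tau/C .
\end{equation}
Let $c$ be the continuum of Lemma \ref{slice}, and take a corresponding tree of thick spots rooted at $\si$. Mark each nonterminal vertex by a point of $X$ within $1$ of its center. Mark each leaf by a point of $\Ga o$ within $R_0$ of the point $q$ in (T3). All marks have weight at least $\tau$, by the minimality of $\tau$ and because $w(o)\ge1$.

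The marks $v',v$ of a vertex and of its child form an edge $(v',v)\in I_H$. Indeed, $d(v',v)\le R$ by (T1) and (T3). If the child is a leaf, then $d(v,H)\le R_0$. Otherwise its center $b[u]$ has height at least $u$ and lies within Euclidean distance $2u$ of $H$, so $\sinh d(b[u],H)\le4$ by (\ref{disthyp}).

By (T2), the centers of distinct nonterminal vertices of generation $l\ge1$ are at Euclidean distance at least $\theta^{l-1}t/20$. Their heights are at most $3\theta^lt$. Hence their hyperbolic distance exceeds $2$, and their marks are distinct. It follows that an element of $I_H$ occurs at most twice among the edges of any one generation.

For $i=1,2$, start at the $i$-th child $(S_i,\theta t,b_i)$ of the root and descend to a leaf, choosing each child with probability $1/2$. For a function $g$ on $X$, let $M_i(g)$ be the expected value of $g$ at the mark of this leaf. A branch has at most $2^{l-1}$ edges of generation $l$, and each is traversed with probability $2^{1-l}$. Summing the increments of $g$ from the mark of the root and applying the Cauchy--Schwarz inequality in each generation, we get
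\begin{equation}\label{flow}
|M_1(g)-M_2(g)|\le2\sum_{l\ge1}2^{(1-l)/2}\sqrt{2/\tau}\ \|\nabla g\|_{\ell^2(I_H)}\le\frac{C}{\sqrt\tau}\,\|\nabla g\|_{\ell^2(I_H)} .
\end{equation}

Write $\pr_{V_H}\nabla G=\nabla G'|_{I_H}$. The set $\phi(c)$ is connected and lies in $H\cap N_{R_0}(\Ga o)$. So any two points of $\Ga o\cap N_{R_0}(\phi(c))$ are joined by a chain of edges of $J_H$. By (\ref{perp}), $G-G'$ takes the same value at the marks of all leaves. Therefore
$$
M_1(G')-M_2(G')=M_1(G)-M_2(G).
$$
Finally, $d(x,\Ga o)\to\infty$ as $\tau\to0$. By (\ref{height}), the points $q$ in (T3) satisfy $h(q)/t\to0$ uniformly. Together with (T2), this shows that for small $\tau$ the marks of the leaves of the $i$-th branch lie in $B(b_i,t/100)$. Since $b_i\in B(a,11t)$ and $|b_1-b_2|\ge t/10$, we have $|M_1(G)-M_2(G)|\ge1/20$. Applying (\ref{flow}) to $G'$ proves (\ref{lower}).

\smallskip
{\bf Step 4. Conclusion.} Let $I(j)=\{(v',v)\in I:d(x,v)<j\}$. Splitting $\nabla G$ into its parts on and off $I(j)$ gives
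$$
\|\pr_{V_H}\nabla G\|\le\|\nabla G\|_{\ell^2(I_H\setminus I(j))}+\|\nabla G\|_{\ell^2(I_H)}\Big(\sum_{e\in I_H\cap I(j)}\|\pr_{V_H}1_e\|^2\Big)^{1/2}.
$$
Integrate over $\cH(\si)$, apply the Cauchy--Schwarz inequality, (\ref{tail}) and (\ref{lower}), and divide by $\sqrt\tau$. The result is
$$
1\le Ce^{-(3-s)j/2}+C\Big(\sum_{e\in I(j)}\kappa(e)\Big)^{1/2},
$$
with $C$ independent of $j$ and $\tau$. Fix $j$ so that the first term is less than $1/2$. The cardinality of $I(j)$ is bounded independently of $x$. By Lemma \ref{dimension}, the second term tends to zero as $\tau\to0$. This is a contradiction. \qed

\bigskip
{\em Proof of Theorem \ref{location}.} Put $R_2=R_1+C_0+C_2$. For each maximal elementary subgroup $P$ let
$$
Y_P=\Ga o\cap N_{R_2}(T_P).
$$
By discreteness, only finitely many of the sets $T_P$ meet $N_{R_2}(o)$. So the pairs $(p,P)$ with $p\in Y_P$ form finitely many $\Ga$-orbits. Hence the groups $P$ with $Y_P\ne\emptyset$ lie in finitely many conjugacy classes. Since $P$ is its own normalizer, each $Y_P$ is a finite union of $P$-orbits. Choose representatives $P_i$ of these classes. Then the convex hull of $Y_{P_i}$ lies within bounded distance of $Q_{P_i}$. If $P_i$ is loxodromic, $Q_{P_i}$ lies within bounded distance of $\Ga o$, so we use only the parabolic $P_i$ to define $Y$.

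It remains to consider a spot which is not thick. Its center $x$ lies within $C_0$ of some $T_P$. Take a tree rooted at this spot. In each branch descend until a thick vertex is reached for the first time, and let $x_1,x_2$ be the centers of these vertices. By (T1) and the inequality $D>2C_0+C_2$, all the preceding centers lie within $C_0$ of the same $T_P$. Thus $d(x_i,T_P)\le C_0+C_2$, and Proposition \ref{thickspots} gives $x_i\in N_{R_1}(Y_P)$. By (T2) and Lemma \ref{top}, $d(x,[x_1,x_2])\le C_1$. So $x$ lies within $C_1+R_1$ of the convex hull of $Y_P$. \qed

\section{Proof of Theorem \ref{main}}

By Selberg's lemma and Lemma \ref{reduction}, we may assume that $\Ga$ is torsion-free, and it suffices to prove that it is hyperbolic relative to finitely many parabolic subgroups.

Let $\mathcal K$ be the Cayley complex of a finite presentation of $\Ga$. Choose an equivariant continuous map $\iota:\mathcal K\to\HH^n$ sending each vertex $g$ to $go$, and choose $R_0$ with $\iota(\mathcal K)\subset N_{R_0}(\Ga o)$. Let $P_1,\dots,P_k$ and $Y$ be given by Theorem \ref{location}, and let $Z$ be the cusped graph of $(\Ga;P_1,\dots,P_k)$. We will show that $Z$ is Gromov-hyperbolic. In this section $C$ denotes constants independent of the loops in $Z$ under consideration.

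Define an equivariant map $f:Z\to\HH^n$ as follows. Write $Q_{P_i}=W_i\times[1,\infty)$ and fix $\xi_i\in W_i$. Set $f(g)=go$. For a vertex of level $m\ge1$ in a horoball over a coset of $P_i$, set $f(g,m)=g\cdot(\xi_i,2^m)$. Send edges to geodesic segments. Then $f$ is Lipschitz, and $f(Z)$ is at finite Hausdorff distance from $Y$.

\begin{lem}\label{proper}
For every $r$ there is $r'$ such that $d(f(z),f(z'))\le r$ implies $d_Z(z,z')\le r'$.
\end{lem}
\proof It suffices to consider vertices. If both levels are bounded, the assertion follows from properness of the action of $\Ga$ on $\HH^n$. For every $\eps'>0$, the vertices of sufficiently large level over $\ga P_i$ are mapped into $T_{\ga P_i\ga^{-1}}(\eps')$. By Lemma \ref{thin}, if one of the two levels is sufficiently large, then so is the other, and $z,z'$ lie in the same horoball. Write $z=(g,m)$ and $z'=(g',m')$. Then $|m-m'|$ is bounded in terms of $r$. Since $P_i$ acts properly and cocompactly on $W_i$, so is $2^{-m}d_{S_i}(g,g')$. This bounds $d_Z(z,z')$. \qed

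\begin{prop}\label{area}
There is a constant $C$ with the following property. Let $\ell$ be an edge loop in $Z$ of length $|\ell|\ge1$, and let $F:Z\to\R^2$ have $1$-Lipschitz coordinates. Then the set of points about which $F\circ\ell$ has nonzero winding number has area at most $C|\ell|$.
\end{prop}
\proof We first fill $f\circ\ell$ by a disk. Associate with $\ell$ a loop $\ell'$ in the $1$-skeleton of $\mathcal K$. Replace each vertex $(g,m)$ by $g$, each horizontal edge of a horoball by a word in the corresponding $S_i$, and each generator by a fixed word in the generators of the presentation. The $f$-image of an edge of $\ell$ and the $\iota$-image of the corresponding part of $\ell'$ lie within bounded distance of a common point of $\Ga o$, or of a common convex set $\ga Q_{P_i}$. Hence the tracks of the geodesic homotopy from $f\circ\ell$ to $\iota\circ\ell'$ lie in $N_C(Y)$. The loop $\ell'$ bounds a disk in $\mathcal K$. Attaching the image of this disk to the homotopy, we obtain a continuous map
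$$
\phi:\Del\to N_C(Y),\qquad \phi|_{\partial\Del}=f\circ\ell .
$$
Every point of $\phi(\Del)$ lies in $N_{R_0}(\Ga o)$ or on one of the tracks.

Choose an upper half-space model, and put
$$
\Lambda=\phi(\partial\Del),\qquad \rho(p)=h(p)+\dist(p,\Lambda).
$$
The function $\rho$ is positive and $2$-Lipschitz for the Euclidean metric. Let $\cS$ be the closed family of continua $S\subset\Del$ such that
$$
\diam\phi(S)\le10^{-3}\min_{\phi(S)}\rho .
$$

\begin{lem}\label{whitney}
If $A$ is an anchor of $\cS$ and $a\in\phi(A)$, then $a[\rho(a)]\in N_C(Y)$.
\end{lem}
\proof Write $r=\rho(a)$. If $h(a)\ge r/2$, then $d(a[r],a)\le\log3$ and we are done. So assume $\dist(a,\Lambda)>r/2$, and set $O=B(a,r/10)$.

Suppose that a track meets $O$. Since it ends on $\Lambda$, it contains two points of $B(a,r/2)$ at Euclidean distance at least $2r/5$. By Lemma \ref{top}, $a[r]$ lies within $C_1$ of this track, and again we are done.

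Otherwise $\phi$ and $O$ form a window. Put $t=r/2000$. Since $\rho\ge4r/5$ on $O$, we have $\cS_t\subset\cS$. Choose $q\in A$ with $\phi(q)=a$, and a $t$-anchor $S$ with $q\in\hat S$. As $S$ does not surround $A$, it meets $A$. Let $a'\in\phi(S\cap A)$. Then $|a'-a|\le2t$, so $(S,t,a')$ is a spot. Its center lies within $2+\log2000$ of $a[r]$, and Theorem \ref{location} applies. \qed

\medskip
Take a fine triangulation of $\Del$. For each vertex $v$ choose an anchor $A_v$ of $\cS$ with $v\in\hat A_v$, and a point $a_v\in\phi(A_v)$. If $v\in\partial\Del$, then $v\in A_v$ and we take $a_v=\phi(v)$. Put
$$
\rho_v=\rho(a_v),\qquad y_v=a_v[\rho_v].
$$
If the triangulation is fine enough, then adjacent vertices $v,v'$ satisfy
$$
\dist(\phi(A_v),\phi(A_{v'}))\le10^{-3}\min_{\phi(\Del)}\rho .
$$
Otherwise, passing to a limit and using (c), we would obtain disjoint anchors $A,A'$ with $\hat A\cap\hat A'\ne\emptyset$, contrary to Lemma \ref{anchor}. It follows that $|a_v-a_{v'}|\le3\cdot10^{-3}\max\{\rho_v,\rho_{v'}\}$, and hence
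\begin{equation}\label{adjacent}
\rho_v\le2\rho_{v'},\qquad d(y_v,y_{v'})\le1 .
\end{equation}

Let $M=\diam\Lambda+\max_\Lambda h$, and fix $\lambda_0\in\Lambda$. If $\rho_v\ge M$, then $|a_v-\lambda_0|\le2\rho_v$, so $d(y_v,\lambda_0[\rho_v])\le2$. By Lemma \ref{whitney} we can therefore choose $z_v\in Z$ with $d(f(z_v),y_v)\le C$, in such a way that $z_v$ depends only on $\lfloor\log\rho_v\rfloor$ when $\rho_v\ge M$.

\begin{lem}\label{count}
The points $z_v$ with $\rho_v\le2M$ lie in at most $C|\ell|$ balls of radius $C$ in $Z$.
\end{lem}
\proof Let $h_1,\dots,h_{|\ell|}$ be the heights of the images of the vertices of $\ell$. The image of the edge issuing from the $i$-th vertex has Euclidean length at most $Ch_i$, and its heights lie between $h_i/C$ and $Ch_i$. Hence $M\le e^{C|\ell|}\min_\Lambda h$. If $\lambda\in\Lambda$ is a point nearest to $a_v$, then
$$
|a_v-\lambda|\le\rho_v,\qquad h(\lambda)\le\rho_v .
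$$
In particular $\rho_v\ge\min_\Lambda h$. So there are at most $C|\ell|$ integral powers $T$ of $2$ for which $T/2<\rho_v\le T$ for one of our vertices.

Fix such a $T$, and choose a maximal Euclidean $T$-separated subset $\Lambda_T$ of $\Lambda\cap\{h\le T\}$. If $T/2<\rho_v\le T$, then $d(y_v,\lambda'[T])\le3$ for some $\lambda'\in\Lambda_T$. If $\Lambda_T$ has more than one point, then each of the disjoint open $T/2$-balls about its points contains a part of $f\circ\ell$ of Euclidean length at least $T/2$ and height at most $2T$. Thus
$$
\#\Lambda_T\le1+C\sum_{i:\ h_i\le CT}h_i/T .
$$
Summing over $T$ gives at most $C|\ell|$. Now apply Lemma \ref{proper}. \qed

\medskip
Define $F':\Del\to\R^2$ by $F'(v)=F(z_v)$, extended affinely over the triangles. By (\ref{adjacent}) and Lemma \ref{proper}, the image of each triangle has diameter at most $C$. If all three vertices of a triangle have $\rho_v\ge M$, then by (\ref{adjacent}) they give at most two distinct points $z_v$, and the image has area zero. All vertices of the other triangles have $\rho_v\le2M$. By Lemma \ref{count}, the area of $F'(\Del)$ is at most $C|\ell|$.

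For $v\in\partial\Del$ we have $d(y_v,\phi(v))=\log2$. By Lemma \ref{proper}, the loops $F'|_{\partial\Del}$ and $F\circ\ell$ are at uniform distance at most $C$, provided the triangulation is fine. Therefore a point about which $F\circ\ell$ has nonzero winding number lies in $F'(\Del)$ or within distance $C$ of the image of $F\circ\ell$. Both sets have area at most $C|\ell|$. This proves Proposition \ref{area}. \qed

\medskip
We can now finish the proof of Theorem \ref{main}. Suppose that $Z$ is not Gromov-hyperbolic. For arbitrarily large $r$, Theorem \ref{bonk} gives a geodesic segment $\alpha$ starting at a point $z_0$, a point $m\in\alpha$, and a path $\beta$ of length at most $Kr$ which joins the endpoints of $\alpha$ outside the open $r$-ball about $m$. Define
$$
F(z)=\big(d_Z(z,z_0),\ \max\{0,\,r-d_Z(z,m)\}\big).
$$
This map sends $\beta$ into the horizontal axis. It sends $\alpha$ onto the graph of a tent function of height $r$ and base $2r$. So the image of the loop formed by $\alpha$ and $\beta$ has winding number $\pm1$ about every point of an open triangle of area $r^2$. Removing backtracking does not change these winding numbers, and yields an edge loop of length at most $2Kr$. Proposition \ref{area} gives $r^2\le2CKr$, which is false for large $r$.

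Thus $Z$ is Gromov-hyperbolic, and $\Ga$ is hyperbolic relative to $P_1,\dots,P_k$. \qed

\section{Applications and an example}

{\em Proof of Corollary \ref{cor1}.} If $\Ga$ contains no $\Z^2$, then $\Pi$ is empty and $\Ga$ is word-hyperbolic. The converse is standard.

A torsion-free subgroup of finite index again satisfies the assumptions of Theorem \ref{main}. Its peripheral subgroups are Bieberbach groups, so they have finite Eilenberg--MacLane spaces. By Dahmani's theorem \cite{Dahmani}, this property passes from the peripheral subgroups to a torsion-free relatively hyperbolic group. This gives Part 2.

In a relatively hyperbolic group, all but finitely many conjugacy classes of elements of finite order meet a peripheral subgroup \cite[Theorem 4.2]{Osin}. A finitely generated virtually abelian group has finitely many such classes. This gives Part 3.

Finally, \cite[Corollary 1.2]{K} states that $cd(\Ga,\Pi)\le\del(\Ga)+1$ whenever $\Ga$ has a finite Eilenberg--MacLane space and $\Pi$ is finite. Applying it to a torsion-free subgroup of finite index gives Part 4. \qed

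\bigskip
{\em Proof of Corollary \ref{cor2}.} For a convex-cocompact group $G$, the Hausdorff dimension of the limit set equals $\del(G)$; see, e.g., \cite{BJ}. A subgroup $\Ga\subset G$ has $\del(\Ga)\le\del(G)$ and contains no $\Z^2$. \qed

\begin{prop}\label{example}
There is a Kleinian group $\Ga\subset\Isom(\HH^5)$, necessarily with $\del(\Ga)\le4$, which has a finite Eilenberg--MacLane space and is not hyperbolic relative to $\Pi$.
\end{prop}
\proof By \cite{IMM5}, there is a cusped hyperbolic $5$-manifold of finite volume whose compact core fibers over the circle. Let $\Ga$ be the fundamental group of the fiber. The fiber is a compact aspherical $4$-manifold. Its boundary components are aspherical and $\pi_1$-injective, and their fundamental groups, which are virtually $\Z^3$, form the set $\Pi$. Suppose that $\Ga$ is hyperbolic relative to $\Pi$. By Belegradek's theorem \cite[Theorem 1.3]{Bel} on aspherical manifolds of dimension $\ge3$ whose groups are hyperbolic relative to the boundary subgroups, $\operatorname{Out}(\Ga)$ is then finite. But $\Ga$ is nonelementary, so its centralizer in the torsion-free lattice is trivial. Hence the monodromy has infinite order in $\operatorname{Out}(\Ga)$, a contradiction. \qed

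\begin{thebibliography}{99}

\bibitem{Bel} I. Belegradek, {\em Aspherical manifolds with relatively hyperbolic fundamental groups}, Geom. Dedicata 129 (2007), 119--144.

\bibitem{BJ} C. Bishop and P. Jones, {\em Hausdorff dimension and Kleinian groups}, Acta Math. 179 (1997), 1--39.

\bibitem{Bonk} M. Bonk, {\em Quasi-geodesic segments and Gromov hyperbolic spaces}, Geom. Dedicata 62 (1996), 281--298.

\bibitem{BP} M. Bourdon and H. Pajot, {\em Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. 558 (2003), 85--108.

\bibitem{Brady} N. Brady, {\em Branched coverings of cubical complexes and subgroups of hyperbolic groups}, J. London Math. Soc. 60 (1999), 461--480.

\bibitem{CMW} C. Connell, D. B. McReynolds and S. Wang, {\em The natural flow and the critical exponent}, arXiv:2302.12665.

\bibitem{Dahmani} F. Dahmani, {\em Classifying spaces and boundaries for relatively hyperbolic groups}, Proc. London Math. Soc. 86 (2003), 666--684.

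\bibitem{Drutu} C. Dru\c{t}u, {\em Relatively hyperbolic groups: geometry and quasi-isometric invariance}, Comment. Math. Helv. 84 (2009), 503--546.

\bibitem{Gaboriau} D. Gaboriau, {\em Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES 95 (2002), 93--150.

\bibitem{Gersten} S. Gersten, {\em Subgroups of word hyperbolic groups in dimension $2$}, J. London Math. Soc. 54 (1996), 261--283.

\bibitem{Gromov} M. Gromov, {\em Hyperbolic groups}, in Essays in Group Theory, MSRI Publ. 8, Springer, 1987, 75--263.

\bibitem{GM} D. Groves and J. Manning, {\em Dehn filling in relatively hyperbolic groups}, Israel J. Math. 168 (2008), 317--429.

\bibitem{Hou} Y. Hou, {\em Accessible CAT$(-1)$ groups of critical exponent less than one}, arXiv:2609.00557.

\bibitem{IMM8} G. Italiano, B. Martelli and M. Migliorini, {\em Hyperbolic manifolds that fiber algebraically up to dimension $8$}, arXiv:2010.10200.

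\bibitem{IMM5} G. Italiano, B. Martelli and M. Migliorini, {\em Hyperbolic $5$-manifolds that fiber over $S^1$}, Invent. Math. 231 (2023), 1--38.

\bibitem{Ksurvey} M. Kapovich, {\em Kleinian groups in higher dimensions}, in Geometry and Dynamics of Groups and Spaces, Progr. Math. 265, Birkh\"auser, 2008, 487--564.

\bibitem{K} M. Kapovich, {\em Homological dimension and critical exponent of Kleinian groups}, Geom. Funct. Anal. 18 (2009), 2017--2054.

\bibitem{KP} M. Kapovich and L. Potyagailo, {\em On the absence of Ahlfors' finiteness theorem for Kleinian groups in dimension three}, Topology Appl. 40 (1991), 83--91.

\bibitem{LW1} B. Liu and S. Wang, {\em Discrete subgroups of small critical exponent}, Geom. Topol. 27 (2023), 2347--2381.

\bibitem{LW2} B. Liu and S. Wang, {\em Actions on CAT$(-1)$ spaces with critical exponent less than $1$}, arXiv:2608.18906.

\bibitem{Osin} D. Osin, {\em Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006), no. 843.

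\bibitem{Robertson} G. Robertson, {\em Crofton formulae and geodesic distance in hyperbolic spaces}, J. Lie Theory 8 (1998), 163--172.

\end{thebibliography}

\end{document}
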